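# The reduced Gutzwiller formula up to times of order 1/h

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cassanas proved a Gutzwiller trace formula, on a fixed time interval, for the restriction of a quantum Hamiltonian to an isotypic component of a finite symmetry group. We prove this formula with a remainder that is explicit in the time $T$ and in the order of truncation. For hyperbolic flows the formula then holds modulo any power of $h$ in the following ranges: $T\le K\log(1/h)$, with $K$ arbitrary, for smooth data; $T\le ch^{-1/(2s-1)}$ for Gevrey data of order $s$; and $T\le c/h$ for analytic data. With two degrees of freedom, the last range is a fixed fraction of the Heisenberg time.

## 1. Setting and results

We work in either of two settings.

**(E)** $X=\mathbb R^d$, $G\subset GL(d,\mathbb R)$ is finite, and $\hat H=\mathrm{Op}^w_h(H)$. Here $H$ is smooth, real, $G$-invariant and bounded below, with $\langle H(z)\rangle\le C\langle H(z')\rangle\langle z-z'\rangle^{m_0}$ for some integer $m_0$, and $|\partial^\alpha H|\le C_\alpha\langle H\rangle$. This is the setting of [C1]. After a linear change of variables, $G\subset O(d)$.

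**(M)** $X$ is a closed Riemannian $d$-manifold, $\hat H$ is the magnetic Schrödinger operator with symbol $H=|p-\mathbf A(q)|^2+V(q)$, and $G$ is a finite group of isometries preserving $\mathbf A$ and $V$.

The action need not be free, and $G$ may be trivial. The data are *Gevrey of order $s\ge1$* if $|\partial^\alpha H(z)|\le C^{1+|\alpha|}\alpha!^s\langle z\rangle^{m_0}$ in (E), or if $X$, the metric, $\mathbf A$ and $V$ are Gevrey of order $s$ in (M). The case $s=1$ is the analytic one.

Assume that $\Omega=\{|H-E|\le\delta_0\}$ is compact and contains no critical point of $H$. Let $\Sigma=\{H=E\}$, let $v$ be the Hamilton vector field and $\Phi_t$ its flow. Fix a real $\psi\in C_c^\infty((E-\delta_0,E+\delta_0))$ equal to $1$ near $E$. For an irreducible character $\chi$ of degree $d_\chi$, put
$$\mathcal G_\chi(f)=\mathrm{Tr}\Big[P_\chi\,\psi(\hat H)f\Big(\frac{E-\hat H}h\Big)\Big],\qquad P_\chi=\frac{d_\chi}{|G|}\sum_g\overline{\chi(g)}\,\hat g,\qquad \hat gu=u\circ g^{-1}.$$
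We take $\hat f(t)=\int f(\mu)e^{-it\mu}d\mu$ in $C_c^\infty((0,\infty))$. Negative times follow from $\mathcal G_\chi(\bar f)=\overline{\mathcal G_\chi(f)}$.

A *twisted orbit* $\gamma$ consists of a trajectory in $\Sigma$, an element $g_\gamma\in G$ and a time $T_\gamma>0$ such that $g_\gamma\Phi_{T_\gamma}=\mathrm{id}$ on the trajectory. The trajectory is closed, with least period $T^\sharp_\gamma\le|G|T_\gamma$. Let $S_\gamma=\int_0^{T_\gamma}p\,dq$, and let $P_\gamma$ be the map induced by $d(g_\gamma\Phi_{T_\gamma})$ on $T\Sigma/\mathbb Rv$. The orbit is *non-degenerate* if $\det(I-P_\gamma)\ne0$. The terms of the trace formula are
$$\mathcal A_{\gamma,k}(f)=\frac{d_\chi}{|G|}\overline{\chi(g_\gamma)}\;\frac{T_\gamma^\sharp\, i^{\sigma_\gamma}e^{iS_\gamma/h}}{2\pi|\det(I-P_\gamma)|^{1/2}}\;h^k(D_{\gamma,k}\hat f)(T_\gamma).$$
Here $\sigma_\gamma\in\mathbb Z/4$, $D_{\gamma,0}=1$, and $D_{\gamma,k}$ is a constant-coefficient differential operator of order at most $2k$. These are the coefficients of the fixed-time expansion (see §5). They do not depend on $h$, on $f$, or on the truncation.

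### Previous results

- Cassanas [C1, Theorems 1.1 and 4.7] proved $\mathcal G_\chi(f)\sim\sum\mathcal A_{\gamma,k}(f)$ in setting (E), for fixed $f$ and non-degenerate orbits. Compact Lie groups are treated, again for fixed $f$, by Cassanas [C2] and Weich [W].
- Without symmetry, times $T\le c\log(1/h)$ with $c$ *small* were reached by Jakobson, Polterovich and Toth [JPT] on negatively curved surfaces, by Schenck [S] for hyperbolic trapped sets, and recently by Moy [M] for Anosov energy levels. Moy also treats pseudodifferential operators on manifolds and rough $h$-dependent perturbations, which we do not consider.
- Faure [F] reached every multiple of $\log(1/h)$ for quantized nonlinear Anosov maps of the 2-torus. He names the Heisenberg time as a major goal.

Apart from exactly solvable cases such as Selberg's formula, I know of no result for hyperbolic systems beyond logarithmic times.

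### New results

**Theorem A.** *Suppose the flow on $\Sigma$ is Anosov. Fix $t_0,K>0$.*

*(i) For every $M$ there is $N$ such that, if $\operatorname{supp}\hat f\subset[t_0,K\log(1/h)]$,*
$$\mathcal G_\chi(f)=\sum_\gamma\sum_{k<N}\mathcal A_{\gamma,k}(f)+O\big(h^M\|\hat f\|_{C^{2N+2}}\big).$$

*(ii) Suppose the data are Gevrey of order $s\ge1$. There is $c>0$ such that, for every integer $M\ge 1$,*
$$\mathcal G_\chi(f)=\sum_\gamma\ \sum_{k<T_\gamma+M}\mathcal A_{\gamma,k}(f)+O(h^M)$$
*as $h\to0$, uniformly over all $f$ with*
$$\operatorname{supp}\hat f\subset[t_0,\,c\,h^{-1/(2s-1)}],\qquad|\hat f^{(l)}(t)|\le K^{l+1}l^{l/2}(1+l/t)^l\quad(l\ge0).\tag{1}$$
*In particular, for analytic data the formula holds up to time $c/h$.*

The derivative bounds in (1) are stable under products, after a change of $K$. They hold uniformly in $T$ for $e^{-(t-T)^2/2}$, and for $\omega(t/T)$ if $\omega\in C_c^\infty((0,\infty))$ is Gevrey of order $3/2$. So (ii) covers both wide time windows and windows of unit width. The Heisenberg time is of order $h^{1-d}$. Thus on an analytic negatively curved surface the formula holds up to a fixed fraction of that time.

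Theorem A follows from an estimate that does not assume hyperbolicity. Give $T^*X$ the Sasaki metric, with exponential map $\mathrm{Exp}$. Let $Y_z=v(z)^\perp$, and let $\mathrm{pr}$ be the orthogonal projection onto it. Fix $0<\kappa\le1/8$ and any sufficiently small $t_*>0$. For $T\ge2t_*$ put
$$n=\lfloor T/t_*\rfloor,\qquad I_m=\tfrac Tn[1-m\kappa,1+m\kappa]\subset[t_*/2,3t_*]\quad(1\le m\le4).$$
A *chain* consists of $g\in G$, points $z_0,\dots,z_n\in\Omega$ with $z_n=g^{-1}z_0$, and times $t_0,\dots,t_{n-1}\in[t_*/4,4t_*]$. Its *defect* is $\max_j\big(\operatorname{dist}(z_{j+1},\Phi_{t_j}z_j)+|H(z_j)-E|\big)$. It is *exact* if the defect is zero. For $\Lambda\ge1$, condition $\mathrm C(T,\Lambda)$ consists of the following two properties.

**(C1)** For every exact chain with times in $I_4$, and all $y_j\in Y_{z_j}$ with $y_n=dg^{-1}y_0$,
$$\sum_{j<n}|y_j|^2\le\Lambda\sum_{j<n}\Delta_j,\qquad\Delta_j=|y_{j+1}-\mathrm{pr}\,d\Phi_{t_j}y_j|^2+|dH(y_j)|^2.$$

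**(C2)** Every chain with times in $I_3$ and defect $\delta\le1/\Lambda$ has its points within $\Lambda\delta$ of those of an exact chain with the same $g$.

**Theorem B.** *There are constants $C$, $C_M$ and $r_N$, independent of $T,\Lambda,h,f$, with the following property. Suppose $\mathrm C(T,\Lambda)$ holds, $\operatorname{supp}\hat f\subset[(1-\kappa)T,(1+\kappa)T]$, $N\ge1$ and $h\le 1/C$. Put*
$$\mathcal N_k=\int|f(\mu)|\,\big(C\Lambda^Ch\,(r_N+\mu^2)\big)^kd\mu.$$
*Then for every $M$,*
$$\Big|\mathcal G_\chi(f)-\sum_\gamma\sum_{k<N}\mathcal A_{\gamma,k}(f)\Big|\le h^{-C}e^{CT}\mathcal N_N+C_Mh^MT^2\|f\|_{L^1},\tag{2}$$
$$\sum_\gamma|\mathcal A_{\gamma,k}(f)|\le\Lambda^Ce^{CT}\mathcal N_k\qquad(k<N).\tag{3}$$
*For $|T_\gamma-T|<\kappa T$, the coefficients of $D_{\gamma,k}$ are $O_k((\Lambda T)^{3k})$. For Gevrey data of order $s$ one has $r_N\le CN^{2s-1}$.*

The essential point is that $C$ does not depend on $N$. The factor $e^{CT}$ occurs once in (2), and not once for each order of the expansion.

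Theorem B contains Cassanas's theorem. The periods of degenerate twisted orbits form a closed subset of $(0,\infty)$. If it misses $\operatorname{supp}\hat f$, split $\hat f$ into finitely many windows with $\kappa$ small and apply Lemma 1(b) below. A general cutoff $\psi$ is handled by Taylor expansion at $E$. For a free action, the twisted orbits regroup into periodic orbits of $\Sigma/G$ as in [C1, §4.3].

The Anosov examples I know lie in setting (M). The next theorem covers chaotic systems on $\mathbb R^d$.

**Theorem C.** *Let $\hat H=-h^2\Delta+V$ on $\mathbb R^d$, where $V\in C_c^\infty(\{|x|<r\})$ is invariant under a finite group $G\subset O(d)$. Let $E>0$ be a regular value whose trapped set is hyperbolic, and let $\delta_0$ be small. Let $\Xi\in C_c^\infty(\mathbb R^d)$ equal $1$ on $\{|x|\le r+1\}$. Then both parts of Theorem A hold for $\mathrm{Tr}[P_\chi\psi(\hat H)f((E-\hat H)/h)\,\Xi]$.*

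**Method.** As in [CRR, C1] we use coherent states, but we insert them after each of $n$ short time steps. The trace becomes an integral over chains, which concentrates near exact chains. There we expand an integral of dimension $O(n)$, losing only a factor $C^n$. Cutting the evolution into bounded steps is familiar from [NZ]. Using accurate local expansions to overcome the exponential number of orbits is Faure's idea [F]. The factorial estimates in Lemma 2 follow the approach of Hagedorn and Joye [HJ].

Below, $C$ and $c$ denote positive constants depending only on the system, $\psi$, $\kappa$ and $t_*$, unless stated otherwise.

## 2. Chains

Take $t_*$ so small that $\operatorname{dist}(\Phi_tz,\Phi_{t'}z)\ge c|t-t'|$ for $z\in\Omega$ and $|t|,|t'|\le4t_*$. The points of an exact chain then determine its times. To *slide* an exact chain is to move each point a short time along the flow, keeping $z_n=g^{-1}z_0$. This does not change its twisted orbit.

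Suppose a chain $(z_j)$ of small defect $\delta$ lies within a small distance $r$ of an exact chain $(\rho_j)$. After sliding $(\rho_j)$ by $O(r)$, we have $z_j=\mathrm{Exp}_{\rho_j}y_j$ with $y_j\in Y_{\rho_j}$ and $|y_j|\le Cr$. If $(z_j)$ is exact, we may slide it instead. The $j$-th times of the two chains differ by $O(\delta+|y_j|+|y_{j+1}|)$, and Taylor's formula gives
$$\Delta_j^{1/2}\le C(\delta+|y_j|^2+|y_{j+1}|^2).\tag{4}$$

**Lemma 1.**

*(a) Assume (C1). Two exact chains with the same $g$, times in $I_4$, and points within $c/\Lambda$ of each other differ by a small slide. The twisted orbits with $T_\gamma\in nI_4$ are non-degenerate, and there are at most $\Lambda^Ce^{CT}$ of them.*

*(b) If all twisted orbits with $T_\gamma\in nI_4$ are non-degenerate, then $\mathrm C(T,\Lambda)$ holds for some $\Lambda$.*

*(c) If the flow on $\Sigma$ is Anosov, then $\mathrm C(T,\Lambda)$ holds with $\Lambda$ independent of $T$.*

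*Proof.* (a) By (C1) and (4), $\sum|y_j|^2\le C\Lambda\max|y_j|^2\sum|y_j|^2$, so $y=0$. Apply this to chains with equal times $T_\gamma/n$. It shows that pairs $(z_0,T_\gamma)$ coming from different twisted orbits with the same $g$ are $c\Lambda^{-1}e^{-CT}$-separated, which gives the count. Finally, the solutions of $\sum\Delta_j=0$ correspond to the fixed vectors of $P_\gamma$.

(b) The last observation and compactness give (C1). By compactness again, a chain with times in $I_3$ and defect $\delta\to0$ is $o(1)$-close to an exact chain. Then (C1) and (4) give $|y|\le C_T(\delta+|y|^2)$, so $|y|\le2C_T\delta$.

(c) This is the usual shadowing argument, cf. [KH]. The maps $\mathrm{pr}\,d\Phi_{t_j}$ on $Y\cap T\Sigma$ are uniformly hyperbolic in a $G$-invariant adapted norm. Sum geometric series forwards on the stable bundle and backwards on the unstable bundle. This inverts $(y_j)\mapsto(y_{j+1}-\mathrm{pr}\,d\Phi_{t_j}y_j)$ on sequences with $y_{j+n}=dg^{-1}y_j$, with $\ell^2$ and $\ell^\infty$ bounds independent of $n$. The component of $y_j$ normal to $\Sigma$ is $O(|dH(y_j)|)$, so (C1) follows.

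For (C2), move the $z_j$ onto $\Sigma$ by $O(\delta)$. Let $F_j$ be the Poincaré maps between the normal sections in $\Sigma$ through consecutive points. They are uniformly $C^2$, and $F_j(0)=O(\delta)$. By continuity of the splitting, $dF_j(0)$ is within $o(1)$ of a hyperbolic map respecting the splitting, uniformly as $\delta\to0$. So the $\ell^\infty$ bound persists, and the contraction principle solves $y_{j+1}=F_j(y_j)$ with $\max|y_j|\le C\delta$. ∎

## 3. One time step

### 3.1. Bookkeeping

Fix an integer $L\ge2$ and $\mu\in\mathbb R$. We shall Taylor expand finitely many compact families of smooth functions $F$, all determined by the system. Choose $B=B_L\ge1$ so that they satisfy
$$|\partial^\alpha F|\le C\,\alpha!\,B^{\max(|\alpha|-2,0)}\qquad(|\alpha|\le2L+C),\tag{5}$$
with an extra factor $\langle z\rangle^{m_0}$ for $H$ in (E). Gevrey classes are stable under composition, inversion and solving ODEs, so for Gevrey data we can take $B=CL^{s-1}$. Put
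$$\zeta=\sqrt h,\qquad\beta=B\sqrt L+|\mu|,\qquad\eta=\zeta\beta.$$

For a polynomial $P=\sum p_\alpha Z^\alpha$ in a bounded number of variables, let $\|P\|=\sum|p_\alpha|\sqrt{|\alpha|!}$. If $\deg P\le l$, the following hold.

- **(P1)** Multiplication by a variable, or differentiation, multiplies $\|P\|$ by at most $\sqrt{l+1}$. A bounded linear substitution multiplies it by at most $C^l$.
- **(P2)** $\|PQ\|\le2^{(l+\deg Q)/2}\|P\|\|Q\|$.
- **(P3)** $|P(Z)|\le\varepsilon^{-l/2}\|P\|e^{\varepsilon|Z|^2}$ for $0<\varepsilon\le1$.
- **(P4)** Let $\Gamma(x,Z)$ be the exponential of a quadratic form with bounded complex coefficients, whose real part is uniformly negative definite in $x$. Then $\int P\,\Gamma\,dx=\tilde P(Z)\int\Gamma\,dx$, where $\tilde P$ has degree at most $l$, has the parity of $P$, and satisfies $\|\tilde P\|\le C^l\|P\|$.

The first three are immediate. For (P4), complete the square and use that normalized centred Gaussian moments of order $m$ are at most $C^m\sqrt{m!}$.

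Call $\mathbf P=\sum_{k<L}\zeta^kP_k$ *tame* if $P_k$ is independent of $h$, has degree at most $3k$ and parity $(-1)^k$, and satisfies $\|P_k\|\le C^{k+1}\beta^k$. Write $C_\varepsilon$ for constants of the form $C\varepsilon^{-C}$. By (P3),
$$\zeta^k|P_k(Z)|\le C(C_\varepsilon\eta)^ke^{\varepsilon|Z|^2}.\tag{6}$$
For scalars or $L^2$ functions depending on variables $Z$, write $u\simeq u'$ if
$$\|u-u'\|\le h^{-C}(C_\varepsilon\eta)^Le^{\varepsilon|Z|^2}\quad\text{whenever }0<\varepsilon\le1\text{ and }C_\varepsilon\eta\le1.$$
Rescaling $\varepsilon$ shows that a weight $e^{C\varepsilon|Z|^2}$ is equally good. By (P2) and (6), a product of two tame sums is $\simeq$ a tame sum.

### 3.2. Coherent states

For $z=(q,p)\in T^*X$ let (cf. [WZ])
$$\varphi_z(x)=\frac{c_h}{(\pi h)^{d/4}}\,\frac{\varrho(\operatorname{dist}(q,x))}{\sqrt{j(q,x)j(x,q)}}\exp\Big(\frac ih\langle p,\exp_q^{-1}x\rangle-\frac{\operatorname{dist}(q,x)^2}{2h}\Big).$$
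Here $j(q,x)$ is the Jacobian of $\exp_q$ at $\exp_q^{-1}x$. In (E) we take $\varrho=c_h=1$. In (M), $\varrho$ is a cutoff with small support, equal to $1$ near $0$, and
$$c_h^{-2}=(\pi h)^{-d/2}\int_{\mathbb R^d}\varrho(|y|)^2e^{-|y|^2/h}dy=1+O(e^{-c/h}).$$
In particular $c_h\simeq1$. With $d\mathfrak m=dz/(2\pi h)^d$,
$$\hat g\varphi_z=\varphi_{gz},\qquad\int|\varphi_z\rangle\langle\varphi_z|\,d\mathfrak m(z)=I.$$
To check the second identity, apply Plancherel's theorem in $p$ to $\int|\langle u,\varphi_z\rangle|^2d\mathfrak m$, and then substitute $q=\exp_xy$.

For $\rho=(q,p)\in\Omega$ and $y=(y_q,y_p)\in T_\rho(T^*X)$, put $\varphi_{\rho,y}=e^{ip\cdot y_q/\zeta}\varphi_{\mathrm{Exp}_\rho(\zeta y)}$. This is intrinsic and $G$-equivariant. In a chart, identify functions with half-densities and put
$$W_\rho u(x)=h^{-d/4}e^{ip\cdot(x-q)/h}u\big((x-q)/\zeta\big).$$

In (M) we use a fixed finite atlas of convex charts, in which $\hat H=\mathrm{Op}_h^w(H+h^2V_2(x))$. We take $t_*$ and $\operatorname{supp}\varrho$ so small that each time step, with all packets meeting it, lies well inside one chart. We include a chart cutoff in $W_\rho$. The errors it causes are supported where the rescaled variable satisfies $\zeta|x|\ge c$. There we may multiply the $k$-th term of a tame sum by $(C\zeta|x|)^{L-k}\ge1$. So these errors are $\simeq0$ by (P1) and (P3), and we omit them.

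**Lemma 2.** *Let $\rho\in\Omega$, $t\in I_4$, $\rho'=\Phi_t\rho$ and $S=\int_0^tp\,dq$. Let $\hat\ell=\mathrm{Op}_1^w(dH(\rho'))$. For $\zeta|y|\le c$ and $\tau\in\mathbb R$,*
$$\varphi_{\rho,y}\simeq W_\rho\big(\mathbf P(x,y)\,\phi_y\big),\tag{7}$$
$$e^{-i(t+\zeta\tau)(\hat H-H(\rho))/h}\varphi_{\rho,y}\simeq e^{iS/h}W_{\rho'}\big(\mathbf P'(x,y,\tau)\,e^{-i\tau\hat\ell}\mathcal M\phi_y\big).\tag{8}$$
*Here $\mathbf P,\mathbf P'$ are tame with leading term $1$, and $\mathcal M$ is a metaplectic operator over $d\Phi_t(\rho)$. The function $\phi_y(x)$ is a centred Gaussian in $(x,y)$. Up to a phase, it is the Heisenberg translate by $y$ of the unit vector $\phi_0$.*

*Proof of (7).* With $\xi=(x,y)$ we have $\varphi_{\rho,y}=c_hW_\rho[a(\zeta\xi)e^{i\Psi(\zeta\xi)/h}]$, where $a$ is smooth and, for $(q',p')=\mathrm{Exp}_\rho y$,
$$\Psi(x,y)=\langle p',\exp_{q'}^{-1}(q+x)\rangle-p\cdot(x-y_q)+\tfrac i2\operatorname{dist}(q',q+x)^2.$$
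The function $\Psi$ vanishes to second order at $0$. Its quadratic part $\Psi_2$ is the sum of a real form in $y$, the term $y_p\cdot(x-y_q)$, and a form in $x-y_q$ with positive definite imaginary part. Set $\phi_y=a(0)e^{i\Psi_2}$, and expand the remaining factor in powers of $\zeta$.

The terms of order $\zeta^k$ with $r$ factors from the exponent have $r\le k$ and degree $k+2r$. The sum of the moduli of their coefficients is at most $(CB)^k/r!$. Since $(k+2r)!\le3^{k+2r}k!\,r!^2$, the expansion is tame.

To bound the remainder, first suppose $B\zeta|\xi|\le c\varepsilon$. Replace $a$ and $\Psi$ by their Taylor polynomials of degrees $L-1$ and $L+1$. The errors in the amplitude and in the exponent are at most $(CB\zeta|\xi|)^L(1+|\xi|^2)$. The exponent $\zeta^{-2}(\Psi-\Psi_2)(\zeta\xi)$ is bounded by $\varepsilon|\xi|^2$. So is its truncation, even for complex $\zeta$ with $B|\zeta||\xi|\le2c\varepsilon$. By Cauchy's estimates the total remainder is at most
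$$(CB\zeta|\xi|/\varepsilon)^Le^{2\varepsilon|\xi|^2}|\phi_y(x)|\le(C_\varepsilon\eta)^Le^{3\varepsilon|\xi|^2}|\phi_y(x)|.$$
Where $B\zeta|\xi|\ge c\varepsilon$, estimate the terms separately. Multiply the exact function by $(CB\zeta|\xi|/\varepsilon)^L\ge1$, and the $k$-th term by the power $L-k$ of the same quantity. Both $\phi_y$ and the exact function are bounded by functions $Ce^{-c|x-x_0|^2}$ with $|x_0|\le C|y|$. Taking $L^2$ norms gives (7).

*Proof of (8).* We evolve under $(1+\zeta\tau/t)(\hat H-H(\rho))$ for times $0\le t'\le t$. Let $\rho_{t'}=\Phi_{t'}\rho$. Taylor expansion gives
$$W_{\rho_{t'}}^{-1}(\hat H-H(\rho))W_{\rho_{t'}}=\sum_{1\le l<m}\zeta^lH_l(t')+\mathcal R_m(t').$$
For the ansatz $e^{iS(t')/h}W_{\rho_{t'}}u(t')$ with $\dot S=p\cdot\dot q$, Hamilton's equations turn the Schrödinger equation into
$$i\dot u=\sum_{k\ge0}\zeta^k\mathcal L_ku,\qquad\mathcal L_k=H_{k+2}+\frac\tau tH_{k+1},$$
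as a formal series. Each $\mathcal L_k$ is a combination of words in the letters $x_i,\partial_{x_i},\tau$. The words have length at most $k+2$ and of the parity of $k$. The moduli of the coefficients sum to at most $C^{k+1}B^k$.

Let $\mathcal M_{t'}$ be the propagator of $H_2$. Conservation of energy gives $H_1(t')\mathcal M_{t'}=\mathcal M_{t'}H_1(0)$. Hence the propagator of $\mathcal L_0$ is $\mathcal U(t')=e^{-i\tau t'H_1(t')/t}\mathcal M_{t'}$. Conjugation by $\mathcal U(t')$ maps letters to bounded linear combinations of letters.

Solve $i\dot u_k=\sum_{l=0}^k\mathcal L_lu_{k-l}$ with $u_k(0)=P_k\phi_y$ by iterating Duhamel's formula. A term is indexed by a decomposition $k=k_0+k_1+\dots+k_r$ with $k_1,\dots,k_r\ge1$. It is an integral over a simplex of volume at most $C^r/r!$. Move all propagators to the right. By (P1), $P_{k_0}$ then produces a polynomial of norm at most $(C\beta)^{k_0}$, times the Gaussian $\mathcal U(t')\phi_y$. At most $k-k_0+2r$ further letters act, and each costs a factor $C\sqrt k$. The resulting polynomial has degree at most $3k$ and norm at most
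$$C^k\beta^{k_0}(B\sqrt k)^{k-k_0}\,k^r/r!\le(C\beta)^k.$$
There are at most $C^k$ terms. So $\sum_{k<L}\zeta^ku_k$ is a tame sum times $\mathcal U(t')\phi_y$.

Up to sign, the error in the equation is
$$\sum_{k<L}\zeta^k\Big(\zeta^{-2}\mathcal R_{L-k+2}+\zeta^{-1}\frac\tau t\mathcal R_{L-k+1}\Big)u_k.\tag{9}$$
We claim that for $2\le m\le L+2$ and $\eta\le1$,
$$\|\mathcal R_mu\|\le C^L\zeta^mB^{m-2}\max_{|\mathsf w|\le m+m_0}L^{(m-|\mathsf w|)/2}\|\mathsf wu\|,\tag{10}$$
where $\mathsf w$ runs over words in $x_i,\partial_{x_i}$, of length $|\mathsf w|$. In (M) this is Taylor's formula for the coefficients of a differential operator, and we may take $m_0=0$.

In (E), the Weyl symbol of $\mathcal R_m$ is $\zeta^m\sum_{|\alpha|=m}w^\alpha e_\alpha(w)$. The integral form of the remainder, (5), and $\zeta BL\le\sqrt L$ give
$$|\partial^{\alpha'}e_\alpha(w)|\le CB^{m-2}(C\sqrt L)^{|\alpha'|}\langle w\rangle^{m_0}\qquad(|\alpha'|\le m+C).$$
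Remove the factors $w_i$ one at a time, using $\mathrm{Op}(w_ie)=\mathrm{Op}(e)\mathrm{Op}(w_i)\pm\frac i2\mathrm{Op}(\partial_{i'}e)$, where $i'$ is the conjugate index. A derivative falling on $e_\alpha$ costs $C\sqrt L$ and lowers the degree by one. A derivative falling on the monomial costs $CL$ and lowers the degree by two. Finally, the Calderón–Vaillancourt theorem with weight $\langle w\rangle^{m_0}$ [Z] uses a fixed number of further derivatives and costs $L^C\le C^L$. This proves (10).

By (10), (P1) and (P3), the expression (9) is $\simeq0$. Unitarity, Duhamel's formula and (7) now give (8). ∎

### 3.3. Averaging in time

We need a smooth probability density $\theta_*$, supported in $[-\kappa t_*,\kappa t_*]$, with
$$|\theta_*^{(k)}|\le C^{k+1}\sqrt{k!}\,L^{k/2}\qquad(0\le k\le L).$$
We use iterated convolution, as in [H, §1.3]. Take a fixed smooth probability density supported in $|t|\le\kappa t_*/3$. Convolve it with its rescalings by the factors $(lL)^{-1/2}$, $1\le l\le L$. These factors sum to at most $2$. Placing one derivative on each of the first $k$ rescalings gives the bound.

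For $b\in I_2$ put
$$\theta(t)=e^{-i\mu t}\theta_*(t-b),\qquad U(t)=e^{it(E-\hat H)/h},\qquad A=\int\theta(t)U(t)\,dt.$$
Then $\|A\|\le1$, $\operatorname{supp}\theta\subset I_3$, and $|\theta^{(k)}|\le C^{k+1}\sqrt{k!}\,\beta^k$ for $k\le L$. In particular, $\theta(t+\zeta\tau)$ is $\simeq$ its Taylor sum, which is tame in $\tau$.

For the remainder estimates in the rest of §3 and in §4, we assume
$$\eta\le(C\Lambda)^{-C}\tag{11}$$
with $C$ large. Put $R=\sqrt{L\log(1/\eta)}$ and $R_1=C_1\Lambda R$, where $C_1$ is a large constant. Since $\zeta R\le\sqrt\eta$, (11) gives $\zeta R_1\le c/\Lambda$. **We write $\nu$ for any quantity that is $O(h^{-C}\eta^{cL})$.** For example, $e^{-cR^2}=\nu$. Taking $\varepsilon=c\Lambda^{-2}$ shows that a quantity $\simeq0$ is $\nu$ on $|Z|\le CR_1$.

**Lemma 3.**

*(a) For $z,z'\in\Omega$ and $t\in I_4$,*
$$|\langle U(t)\varphi_z,\varphi_{z'}\rangle|\le Ce^{-c\operatorname{dist}(z',\Phi_tz)^2/h}+\nu.$$

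*(b) Let $\rho\in\Sigma$, $t\in I_4$, $y\in Y_\rho$, $y'\in Y_{\rho'}$ and $|y|,|y'|\le R_1$. Then*
$$\zeta^{-1}e^{-iS/h}\langle A\varphi_{\rho,y},\varphi_{\rho',y'}\rangle=\mathcal K(y,y')\,\mathbf Q(y,y')+\nu,\qquad\mathcal K=\int\langle e^{-i\tau\hat\ell}\mathcal M\phi_y,\phi_{y'}\rangle\,d\tau.$$
*The sum $\mathbf Q$ is tame, $Q_0=\theta(t)$, and $e^{i\mu t}Q_k$ is a polynomial in $\mu$ of degree at most $k$. The function $\mathcal K$ is a non-zero centred Gaussian, and*
$$|\mathcal K|\le C\exp\big(-c|y'-\mathrm{pr}\,d\Phi_ty|^2-c|dH(y)|^2\big).\tag{12}$$

*(c) If $z,z'\in\Omega$ and $|H(z)-E|\ge\zeta R$, then $\langle A\varphi_z,\varphi_{z'}\rangle=\nu$.*

*Proof.* (a) Apply (8) at $z$ and (7) at $z'$, with $y=0$ and $\tau=0$. If the base points of $\Phi_tz$ and $z'$ are a fixed distance apart, the product is $\nu$ by localization in position. Otherwise both packets lie in one chart. Put $w=(z'-\Phi_tz)/\zeta$. Up to a phase and an error $\nu$, the product is that of two tame sums times centred Gaussians, one of them translated by $w$. By (P4) and (P3) it is at most $Ce^{-c|w|^2}\sum_k(C_\varepsilon\eta)^ke^{\varepsilon|w|^2}$. Take $\varepsilon$ small and fixed.

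(b), (c) Allow any $\rho\in\Omega$ and any $|y|,|y'|\le R_1$, and put $\lambda=(H(\rho)-E)/\zeta$. Write the time variable in $A$ as $t+\zeta\tau$. By (a), the region $|\tau|\ge CR_1$ contributes $\nu$. In the remaining region, Lemma 2 and (P4) show that the integrand is
$$e^{iS/h}e^{-it\lambda/\zeta}\,e^{-i\tau\lambda}\,\Gamma\,\mathbf P''(y,y',\tau)+\nu,\qquad\Gamma=\langle e^{-i\tau\hat\ell}\mathcal M\phi_y,\phi_{y'}\rangle.$$
Here $\mathbf P''$ is tame and includes the Taylor sum of $\theta$, which carries all the dependence on $\mu$.

The operator $e^{-i\tau\hat\ell}$ is the Heisenberg translation by $\tau v$, so $|\Gamma|\le Ce^{-c|y'-d\Phi_ty-\tau v|^2}$. By (6), we may extend the integral of the main term to all $\tau$ at cost $\nu$. By (P4), it becomes $\mathcal K_\lambda\mathbf Q(y,y',\lambda)$ times the constant phases, with $\mathbf Q$ tame and $\mathcal K_\lambda=\int e^{-i\tau\lambda}\Gamma\,d\tau$.

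The bound on $\Gamma$ gives $|\mathcal K_\lambda|\le Ce^{-c|\mathrm{pr}(y'-d\Phi_ty)|^2}$. On the other hand, $\mathcal K_\lambda/2\pi$ is the density at $-\lambda$ of the spectral measure of $\hat\ell$ between $\mathcal M\phi_y$ and $\phi_{y'}$. In each of these states $\hat\ell$ has a normal distribution with variance comparable to $1$. In the first state its mean is $dH(y)$. So Cauchy–Schwarz gives $|\mathcal K_\lambda|\le Ce^{-c(\lambda+dH(y))^2}$. The geometric mean of the two bounds at $\lambda=0$ is (12). This proves (b).

For (c), by (a) we may assume that $z'=\mathrm{Exp}_{\Phi_tz}(\zeta y')$ with $t\in I_3$ and $|y'|\le R\le|\lambda|$. Take $\rho=z$ and $y=0$. Then $|\mathcal K_\lambda\mathbf Q|\le Ce^{-c\lambda^2+2\varepsilon\lambda^2}=\nu$. ∎

## 4. The trace of $n$ steps

Fix $g\in G$ and assume $\mathrm C(T,\Lambda)$. In this section $\gamma$ runs over the twisted orbits with $g_\gamma=g$ and $T_\gamma\in nI_4$.

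**Proposition 4.** *There are numbers $c_{\gamma,k}$, $0\le k<L$, independent of $h$ and zero for odd $k$, with the following properties.*

*(i) $\sum_\gamma|c_{\gamma,k}|\le\Lambda^Ce^{CT}(C\Lambda^C\beta)^k$.*

*(ii) Under (11),*
$$\mathrm{Tr}\big(\hat g\psi(\hat H)A^n\big)=\sum_\gamma e^{iS_\gamma/h}\sum_{k<L}\zeta^kc_{\gamma,k}+e^{CT}\nu+O(nh^\infty),$$
*where the last term is uniform in all other parameters.*

*(iii) $c_{\gamma,k}=T^\sharp_\gamma i^{\sigma_\gamma}|\det(I-P_\gamma)|^{-1/2}e^{-i\mu T_\gamma}p_{\gamma,k}(b,\mu)$, where $p_{\gamma,k}$ is a polynomial in $\mu$ of degree at most $k$, and*
$$p_{\gamma,0}=\theta_*^{*n}(T_\gamma-nb),\qquad|p_{\gamma,k}|\le C(Cn\beta)^k(\Lambda k)^{3k/2}.$$

*Proof.* **Step 1: the coefficients.** Let $\mathcal Z$ be the set of exact chains $(\rho_j,t_j)$ with group element $g$ and times in $I_4$. It is the disjoint union of connected sets $\mathcal Z_\gamma$, parametrized by $\rho_0\in\gamma$ and by the times, subject to $\sum t_j=T_\gamma$. Let $d\rho_j$ be the time measure along the trajectory. Then $\prod_{j<n}d\rho_j=d\rho_0\,dt_0\cdots dt_{n-2}$. By Lemma 1(a), $\mathcal Z$ has volume at most $\Lambda^Ce^{CT}$.

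Normalize $dy$ on $Y_\rho$ so that $d\rho\,dy$ is Liouville measure at $\rho$. In the coordinates $z=\mathrm{Exp}_\rho(\zeta y)$ near a trajectory,
$$d\mathfrak m(z)=(2\pi)^{-d}\zeta^{-1}J(\rho,\zeta y)\,d\rho\,dy,\qquad J(\rho,0)=1.$$
Let $\mathcal K_j$ and $\mathbf Q_j$ be given by Lemma 3(b) for the $j$-th step, and absorb into $\mathbf Q_j$ the tame Taylor sum of $J(\rho_j,\zeta y_j)$. They are functions of $(y_j,y_{j+1})$, with $y_n=dg^{-1}y_0$. Define
$$c_{\gamma,k}=\int_{\mathcal Z_\gamma}\prod_jd\rho_j\sum_{k_0+\dots+k_{n-1}=k}\int\prod_j\mathcal K_jQ_{j,k_j}\frac{dy_j}{(2\pi)^d}.\tag{13}$$
By (12), (P3) with $\varepsilon=c\Lambda^{-2}$, and (C1),
$$\Big|\prod_j\mathcal K_jQ_{j,k_j}\Big|\le C^n(C\Lambda^C\beta)^ke^{-c\sum\Delta_j},\qquad\int e^{-c\sum\Delta_j}\prod_jdy_j\le C^n\Lambda^d.\tag{14}$$
For the second bound, use $2\sum\Delta_j\ge\sum_{j<n-1}\Delta_j+|y_0|^2/\Lambda$, and integrate over $y_{n-1},\dots,y_0$ in this order. The sum in (13) has at most $2^{n+k}$ terms, so (i) follows. For odd $k$ the integrand is odd in $y$, so $c_{\gamma,k}=0$.

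Under (11) we have $\Lambda,R_1\le h^{-1/2}$, and both the trace and the orbit sum in (ii) are $O(h^{-C}e^{CT})$. Hence (ii) is trivial if $\eta^L$ exceeds a fixed power of $h$. We may therefore assume that the finitely many quantities $\nu$ below are smaller than any prescribed fixed power of $h$.

**Step 2: an integral over chains.** Let $\Pi=\int_\Omega|\varphi_z\rangle\langle\varphi_z|\,d\mathfrak m$. Then $0\le\Pi\le1$ and $\mathrm{Tr}\,\Pi\le Ch^{-d}$. By the functional calculus [R, Z], $\psi(\hat H)$ equals, up to $O(h^\infty)$ in trace norm, the quantization of a symbol compactly supported in the interior of $\Omega$. Non-stationary phase then gives $\|\psi(\hat H)(1-\Pi)\|_{\rm tr}=O(h^\infty)$. Since $A$ and $\Pi$ are contractions,
$$\psi(\hat H)\big(A^n-(A\Pi)^n\big)=\sum_{j=1}^nA^j\psi(\hat H)(1-\Pi)(A\Pi)^{n-j}$$
has trace norm $O(nh^\infty)$, with no exponential factor. Integrating by parts $L$ times in $t$ gives $\|(1-\psi(\hat H))A\|\le(C\eta^2)^L$. So, up to the errors allowed in (ii), the trace equals
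$$\mathrm{Tr}\big(\hat g(A\Pi)^n\big)=\int_{\Omega^n}\prod_{j<n}\langle A\varphi_{z_j},\varphi_{z_{j+1}}\rangle\,d\mathfrak m(z_j),\qquad z_n=g^{-1}z_0.\tag{15}$$

**Step 3: restriction to a tube.** Let $\mathcal T$ be the set of points $(\mathrm{Exp}_{\rho_j}\zeta y_j)_j$ with $(\rho_j)\in\mathcal Z$, $y_j\in Y_{\rho_j}$ and $|y_j|\le R_1$. This parametrization is injective. Indeed, the base chains of two preimages differ by a small slide, by Lemma 1(a). They then coincide, by uniqueness of tubular coordinates along a short piece of trajectory.

By (C2) and sliding, $\mathcal T$ contains the points of every chain with times in $I_3$ and defect at most $2\zeta R$. This fixes $C_1$. The times of the base chain lie in $I_4$ because they differ from the given ones by $O(\zeta R_1)$. Hence, by Lemma 3(a) and (c), at each point outside $\mathcal T$ some factor in (15) is $\nu$. Lemma 3(a) also gives
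$$\sup_{z\in\Omega}\int_\Omega|\langle A\varphi_z,\varphi_{z'}\rangle|\,d\mathfrak m(z')\le C.$$
Cut the cycle at the small factor and integrate the other factors successively. The complement of $\mathcal T$ contributes at most $nC^n\mathfrak m(\Omega)\nu=e^{CT}\nu$.

**Step 4: expansion in the tube.** In the coordinates $(\rho_j,y_j)$, the phases in the definition of $\varphi_{\rho_j,y_j}$ cancel around the cycle, and the actions $S_j$ of the steps sum to $S_\gamma$. The integrand is therefore $e^{iS_\gamma/h}\prod_j\mathsf K_j\,d\rho_j\,dy_j/(2\pi)^d$, where
$$\mathsf K_j=\zeta^{-1}e^{-iS_j/h}J(\rho_j,\zeta y_j)\langle A\varphi_{\rho_j,y_j},\varphi_{\rho_{j+1},y_{j+1}}\rangle=\mathcal K_j\mathbf Q_j+\nu.$$
We have $\int_{|y_{j+1}|\le R_1}|\mathsf K_j|\,dy_{j+1}\le C$. This follows from Lemma 3(a) and $|\theta|\le C$, by integrating in the flow-box coordinates $(t,w)\mapsto\Phi_{-t}\mathrm{Exp}_{\rho_{j+1}}w$. The same bound then holds for $\mathcal K_j\mathbf Q_j$. Replace the factors one at a time, cutting the cycle at the error as in Step 3. The total cost is $e^{CT}\nu$.

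Now expand $\prod_j\mathbf Q_j$ and use (14). The terms of total order $k\ge L$ contribute at most
$$\Lambda^Ce^{CT}\sum_{k\ge L}(C\Lambda^C\eta)^k=e^{CT}\nu.$$
If some $|y_j|>R_1$, then $\sum\Delta_j\ge R^2$ by (C1). So extending the remaining integrals to all $y$ also costs $e^{CT}\nu$. This proves (ii).

**Step 5: the Gaussian integral.** We claim that on $\mathcal Z_\gamma$
$$\Upsilon:=\int\prod_j\mathcal K_j\frac{dy_j}{(2\pi)^d}=i^{\sigma_\gamma}|\det(I-P_\gamma)|^{-1/2}.\tag{16}$$
A change of chart acts on the profiles $\phi_y$ by a unitary linear substitution followed by multiplication by $e^{i\cdot(\text{real quadratic form})}$. Such an operator is metaplectic up to a power of $i$. The same holds for the identification given by $g$. After a metaplectic conjugation at each $\rho_j$, we may therefore assume that $\hat\ell=-i\partial_{x_1}$ and $v=\partial_{x_1}$ at every point, and that each $\mathcal M_j$ is metaplectic up to a power of $i$.

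Let $\mathcal Iu(x')=\int u(x_1,x')\,dx_1$. Then $\mathcal K_j=\langle\mathcal I\mathcal M_j\phi_{y_j},\mathcal I\phi_{y_{j+1}}\rangle$. A linear symplectic map fixing $\partial_{x_1}$ is the product of a symplectic map of $(x',\xi')$ and the time-one flow of a Hamiltonian $\xi_1l(\xi_1,x',\xi')$ with $l$ linear. Since $\mathcal I\partial_{x_1}=0$, we obtain $\mathcal I\mathcal M_j=\mathcal M_j'\mathcal I$. Here $\mathcal M_j'$ is, up to a power of $i$, metaplectic over the induced map of $T\Sigma/\mathbb Rv$.

Let $\mathsf T(w)$ be the Heisenberg translations on $L^2(\mathbb R^{d-1})$. Write $y$ modulo $\mathbb Rv$ as $(\xi_1,w)$, so that $dy=d\xi_1dw$. Up to a phase, $\mathcal I\phi_y=\mathsf T(w)u_{\xi_1}$ with $u_{\xi_1}=\mathcal I(e^{i\xi_1x_1}\phi_0)$. By Plancherel's theorem, $\int\|u_{\xi_1}\|^2d\xi_1=2\pi$. Hence $(2\pi)^{-d}\int|\mathcal I\phi_y\rangle\langle\mathcal I\phi_y|\,dy=I$. Integrating out $y_1,\dots,y_{n-1}$ gives
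$$\Upsilon=(2\pi)^{-d}\iint\langle\mathcal M'\mathsf T(w)u_{\xi_1},\mathsf T(w)u_{\xi_1}\rangle\,dw\,d\xi_1,$$
where $\mathcal M'=\mathcal M'_{n-1}\cdots\mathcal M'_0$ lies over $P_\gamma$. The Mehlig–Wilkinson formula [dG] states that such an operator has the form
$$\mathcal M'=(2\pi)^{1-d}\,i^{\sigma}|\det(I-P_\gamma)|^{-1/2}\int e^{i\mathfrak q(w)}\mathsf T(w)\,dw,$$
with $\sigma\in\mathbb Z$ and $\mathfrak q$ a real quadratic form. The commutation relations for $\mathsf T$ and Fourier inversion now give (16). The factor $i^\sigma$ is constant on $\mathcal Z_\gamma$, because $\Upsilon$ is independent of the charts and continuous there.

**Step 6: proof of (iii).** The form of $c_{\gamma,k}$ and the value of $p_{\gamma,0}$ follow from (13), (16) and Lemma 3(b).

By (12) and (C1), $\prod\mathcal K_j$ is a constant times $e^{-\mathcal Qy\cdot y/2}$, where $\mathcal Q$ is symmetric and $\operatorname{Re}\mathcal Q\ge c/\Lambda$. Thus $\|\mathcal Q^{-1}\|\le C\Lambda$. By Wick's formula, the normalized integral of a monomial of degree $l$ is at most $(C\Lambda l)^{l/2}$, whatever the dimension. So each inner integral in (13) is at most
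$$|\Upsilon|\,(C\beta)^k(\Lambda k)^{3k/2}\prod_{j:\,k_j=0}|\theta(t_j)|.$$
There are at most $n^k$ terms. Integrate over $\mathcal Z_\gamma$, using $\int|\theta|=1$ and $|\theta|\le C$. ∎

## 5. Proofs of the theorems

### Proof of Theorem B

For $t\in nI_1$ we have $n\int_{I_2}\theta_*^{*n}(t-nb)\,db=1$, because $\theta_*^{*n}$ is a probability density supported in $[-\kappa T,\kappa T]$. Also $A^n=\int e^{-i\mu t}\theta_*^{*n}(t-nb)U(t)\,dt$. Fourier inversion gives the exact identity
$$f\Big(\frac{E-\hat H}h\Big)=\frac n{2\pi}\int_{\mathbb R}\int_{I_2}f(\mu)\,A^n\,db\,d\mu.\tag{17}$$

Let $c_0\le1$ be the constant $c$ in the error $\nu$ of Proposition 4(ii). For all $\mu$ and all integers $1\le N'\le c_0L/2$,
$$\Big|\mathrm{Tr}\big(\hat g\psi(\hat H)A^n\big)-\sum_\gamma e^{iS_\gamma/h}\sum_{k<N'}h^kc_{\gamma,2k}\Big|\le h^{-C_0}e^{CT}(C\Lambda^C\eta)^{2N'}+O(nh^\infty),\tag{18}$$
with a fixed integer $C_0$. Under (11), this follows from Proposition 4(ii), using (i) for the terms of order at least $2N'$. If (11) fails, we may enlarge $C$ so that $C\Lambda^C\eta\ge2$. Then (18) follows from (i) and the bound $Ch^{-d}$ on the trace.

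Take $L=C_2N$, where the integer $C_2$ is so large that $N'=N+C_0$ is allowed for every $N\ge1$. Put $r_N=B_L^2L$. Then $\eta^2\le2h(r_N+\mu^2)$, and $r_N\le CN^{2s-1}$ for Gevrey data. Define
$$D_{\gamma,k}=n\int_{I_2}p_{\gamma,2k}(b,i\partial_t)\,db.$$
Insert (18) with $N'=N$ into (17), and sum over $g$. Orbits with $T_\gamma$ outside the interior of $nI_1$ drop out, since all derivatives of $\hat f$ vanish there. For the others, $D_{\gamma,0}=1$. This proves (2). Proposition 4(i) gives (3).

It remains to show that $\sigma_\gamma$ and $D_{\gamma,k}$, $k<N$, do not depend on the choices made. Fix $\gamma$. Let $\Omega_\gamma$ be a closed neighbourhood of its trajectory, disjoint from the finitely many other trajectories involved, and let $\Pi_\gamma=\int_{\Omega_\gamma}|\varphi_z\rangle\langle\varphi_z|\,d\mathfrak m$. Inserting $\Pi_\gamma$ to the right of $A^n$ restricts $z_0$ to $\Omega_\gamma$ in (15). Increase $\Lambda$, which does not change the coefficients, so that under (11) this restriction keeps exactly the tubes around this trajectory.

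Take a fixed $\hat f$ supported close to $T_\gamma$. The argument above with $N'=N+C_0$ shows that, as $h\to0$,
$$\mathrm{Tr}\Big[\hat g_\gamma\psi(\hat H)f\Big(\frac{E-\hat H}h\Big)\Pi_\gamma\Big]=\frac{T_\gamma^\sharp i^{\sigma_\gamma}e^{iS_\gamma/h}}{2\pi|\det(I-P_\gamma)|^{1/2}}\sum_{k<N}h^k(D_{\gamma,k}\hat f)(T_\gamma)+O(h^N).$$
The left side does not involve $N,T,\kappa,t_*$ or $\theta_*$. Hence neither do the coefficients: they are those of the fixed-time contribution of $\gamma$.

We may therefore take $N=k+1$ and $|\mu|\le1$ in Proposition 4(iii). For $k\ge1$ this bounds the coefficients of $D_{\gamma,k}$ by $C_kn^{2k+1}\Lambda^{3k}=O_k((\Lambda T)^{3k})$. ∎

### Proof of Theorem A

Take $\kappa=1/8$ and $t_*\le t_0/4$, with $t_0$ as in the statement. By Lemma 1(c), $\Lambda$ is a constant. Choose $\omega\in C_c^\infty((7/8,9/8))$, Gevrey of order $3/2$, such that $\sum_{j\in\mathbb Z}\omega(t/T_j)=1$ for $t>0$, where $T_j=(11/10)^j$. Put $\hat f_j=\hat f\,\omega(\cdot/T_j)$. Then
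$$\int|f_j(\mu)|\,\mu^{2k}d\mu\le CT_j\big(\|\hat f_j^{(2k)}\|_\infty+\|\hat f_j^{(2k+2)}\|_\infty\big).\tag{19}$$
We apply Theorem B to each non-zero $f_j$. In both parts $T_j=O(1/h)$, so the last term of (2) sums to $O(h^\infty\|\hat f\|_{C^2})$.

(i) Here $e^{CT_j}\le h^{-2CK}$, and $C$ does not depend on $N$. Take $N>M+C+2CK+1$ and use (19).

(ii) For the $j$-th window take $N=\lceil2T_j\rceil+M+C'$, where $C'$ is an integer at least the constant $C$ of (2). For $l\le2N+2$ and $t\ge T_j/2$ we have $(1+l/t)^l\le C_M9^l$. So (1) and Leibniz's rule give $|\hat f_j^{(l)}|\le C_{K,M}(C_KN)^{l/2}$. By (19),
$$\mathcal N_k\le C_{K,M}T_jN\,x^k\quad(k\le N),\qquad x=C_KhN^{2s-1}.$$
The constant $C_K$ does not depend on $M$. Hence we can choose $c$ in (1), independently of $M$, so that $x\le x_0:=e^{-2C-2}$ for all small $h$.

The first term on the right of (2) is controlled by
$$h^{-C}x^N\le(C_KN^{2s-1})^{M+C'}h^Mx_0^{2T_j}.$$
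We must also discard the terms with $T_\gamma+M\le k<N$. These have $k\ge T_j/2+M$. By (3) they are controlled by
$$\sum_{k\ge T_j/2+M}x^k\le2(C_KN^{2s-1})^Mh^Mx_0^{T_j/2}.$$
Since $e^{CT_j}x_0^{T_j/2}=e^{-T_j}$, the $j$-th window contributes an error of at most $C_{K,M}h^M(1+T_j)^{C_M}e^{-T_j}$. These errors sum to $O(h^M)$. ∎

### Proof of Theorem C

Let $\operatorname{supp}\Xi\subset\{|x|<r'\}$ and $\delta_0<E$. Redefine $\Omega=\{|q|\le r'+2,\ |H-E|\le\delta_0\}$.

Extend chains by $z_{j+n}=g^{-1}z_j$. A limit of chains with defects tending to zero is a bounded trajectory. So chains of small defect lie close to the trapped set, uniformly in $n$. The proof of Lemma 1(c) therefore applies, with the splitting extended continuously to a neighbourhood of the trapped set. Apart from this, only Step 2 of Proposition 4 has to be changed.

Let $\tilde\Xi$ be a Borel sum of the formal series $e^{-h\Delta/4}\Xi$, and put $\Pi_0=\int_\Omega\tilde\Xi(q)|\varphi_z\rangle\langle\varphi_z|\,d\mathfrak m$. The same integral over all of $\mathbb R^{2d}$ is multiplication by $e^{h\Delta/4}\tilde\Xi$. Hence $\|\psi(\hat H)(\Xi-\Pi_0)\|_{\rm tr}=O(h^\infty)$. Also $\Pi_0=\Pi_0\mathbf 1_{|x|\le r'+1}+O(h^\infty)$ in trace norm. Write
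$$\psi(\hat H)\big(A^n-(A\Pi)^{n-1}A\big)\Pi_0=\sum_{j=1}^{n-1}A^j\psi(\hat H)(1-\Pi)(A\Pi)^{n-1-j}A\Pi_0.$$
By cyclicity, each term has trace $O(h^\infty)$ against $\hat g$, provided that
$$\|\mathbf 1_{|x|\le r'+1}U(t')u\|=O(h^\infty),\qquad u=\psi(\hat H)(1-\Pi)U(t)\varphi_z,\tag{20}$$
uniformly in $t'\ge0$, $t\in I_3$ and $z\in\Omega$.

The state $u$ is microlocalized in the compact set of points $(q,p)\in\bigcup_{t\in[t_*/2,3t_*]}\Phi_t(\Omega)$ with $|q|\ge r'+2$. At such points $|p|^2\ge E-\delta_0$ and $q\cdot p\ge0$, since otherwise the backward trajectory would never meet $\Omega$. Thus $u=\mathrm{Op}_h^w(e)u+O(h^\infty)$, with $e\in C_c^\infty$ supported close to this outgoing set. Non-stationary phase gives
$$\|\mathbf 1_{|x|\le r'+1}e^{it'h\Delta}\mathrm{Op}^w_h(e)\|=O(h^\infty\langle t'\rangle^{-2})\qquad(t'\ge0).$$
Since $V$ is supported in this ball, Duhamel's formula yields (20).

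We remove $\psi(\hat H)$ as before and arrive at (15) with the extra bounded weight $\tilde\Xi(q_0)$. The trapped set lies in $\{|q|\le r\}$, so this weight equals $1$ on $\mathcal T$. The rest of the proof is unchanged. ∎
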